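\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title{Birkhoff standard forms in a general coordinate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every linear differential system of Poincar\'e rank $r\ge1$ becomes a polynomial system of degree at most $r+1$ after a meromorphic gauge transformation and an arbitrarily small change of the independent variable.
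The degree $r+1$ is optimal for every $r$.
If the monodromy has one Jordan block for each eigenvalue, it is enough to move the simple pole of the standard form off the origin.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An irregular singular point of a linear differential equation has only finitely many analytic invariants, so one expects it to have a small polynomial model.
Consider a system of $n$ equations
\begin{equation}\label{eq:system}
z\frac{dy}{dz}=A(z)y,\qquad A(z)=z^r\big(A_0+A_1z^{-1}+\cdots\big),\qquad r\ge1,
\end{equation}
where the series converges near $z=\infty$.
When $A_0\ne0$, the integer $r$ is the Poincar\'e rank.
A \emph{Birkhoff standard form} of \eqref{eq:system} is a gauge equivalent system in which $A$ is a polynomial.
Such a system has just one other singularity, a simple pole at the origin.

Birkhoff \cite{Bi} asserted that a holomorphic gauge transformation always yields a standard form of degree at most $r$.
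This was disproved by Gantmacher and by Masani \cite{Ma}.
Birkhoff's reduction problem asks whether a meromorphic gauge transformation does so (see the survey \cite{Ba04}, and \cite{BMM}).
The answer is positive when $A_0$ has distinct eigenvalues \cite{Tu}, when $n=2$ \cite{JLP} or $n=3$ \cite{Ba89}, and when the system is irreducible \cite{Bo}.
For an arbitrary system, Gontsov--Vyugin \cite[Corollary~1]{GV} obtain a standard form of degree at most $nr$.

\medskip

A singular point comes with no preferred local coordinate, but the degree of its standard forms depends on one.
In this paper we let the coordinate vary, and we determine the optimal degree.
It does not involve the number of equations.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro-main}
For every system \eqref{eq:system}, there are arbitrarily small constants $c_0,\dots,c_{r-2}$ such that the substitution
\begin{equation}\label{eq:coordinate}
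z=\varphi_c(w)=w+c_0+c_1w^{-1}+\dots+c_{r-2}w^{2-r},
\end{equation}
followed by a meromorphic gauge transformation, turns \eqref{eq:system} into
\[
w\frac{dy}{dw}=P(w)y,\qquad P\text{ a polynomial of degree at most }r+1.
\]
\end{theorem}

The substitution is the identity for $r=1$, and a translation for $r=2$.
Recall that a matrix is \emph{non-derogatory} if it has one Jordan block for each eigenvalue.
For such monodromy a translation suffices for all $r$, so we can keep the original variable.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro-translation}
Assume that the monodromy of \eqref{eq:system} is non-derogatory.
For every sufficiently small $c\ne0$, the system is meromorphically gauge equivalent to
\[
(z-c)\frac{dy}{dz}=P(z)y,\qquad P\text{ a polynomial of degree at most }r+1.
\]
\end{theorem}

Both theorems are sharp.

\begin{theorem}[see Theorem~\ref{thm:sharp}]\label{thm:intro-sharp}
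For every $r\ge1$, there is a system of Poincar\'e rank $r$, with non-derogatory monodromy, which is not meromorphically equivalent to a standard form of degree at most $r$ in any local coordinate at infinity.
\end{theorem}

Thus the coordinate-free form of Birkhoff's problem has a negative answer, and the defect is exactly one.
Our results do not answer the following question.

\begin{question}
What is the optimal degree, as a function of $n$ and $r$, when both the coordinate and the position of the simple pole are prescribed?
\end{question}

Let us outline the proof of Theorem~\ref{thm:intro-main}.
As in Bolibrukh's work \cite{AB}, we extend the system to a vector bundle with connection on $\PP^1$, and we must make this bundle trivial.
In Section~\ref{sec:cyclic}, a Wronskian computation produces an extension which is nearly semistable as a connection, and whose leading coefficient is non-derogatory.
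In Section~\ref{sec:moving}, we vary a finite jet of the coordinate at infinity.
For a general jet, consecutive degrees in the splitting of the bundle differ by at most one.
This is an argument of Grauert--M\"ulich type.
The principle that isomonodromic deformation improves the stability of a bundle is taken from Heu \cite{He}, Biswas--Heu--Hurtubise \cite{BHH} and Landesman--Litt \cite{LL}.
In Section~\ref{sec:reduction}, we trivialize the bundle by shearing along the flag generated by a general cyclic vector, which costs one unit of Poincar\'e rank.

In Section~\ref{sec:examples}, we construct the systems of Theorem~\ref{thm:intro-sharp}.
A high symmetric power of a rank two bundle of odd degree is far from trivial in every coordinate.
We surround two such symmetric powers by small systems which prevent their lattices from moving.
The use of Jordan blocks to constrain lattices comes from Bolibrukh's counterexamples to Hilbert's twenty-first problem \cite{AB}.

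\section{Review of lattices and vector bundles}\label{sec:review}

Let $K=\CC(\{z^{-1}\})$ and $\widehat K=\CC((z^{-1}))$, with the derivation $\theta=z\,d/dz$.
A \emph{connection} is a finite-dimensional $K$-vector space $V$ with an operator $\theta$ satisfying the Leibniz rule.
The system \eqref{eq:system} corresponds to $K^n$ with the operator $z\,d/dz-A$, and meromorphic gauge transformations are changes of basis.

Completion identifies $\CC\{z^{-1}\}$-lattices in $V$ with $\CC[[z^{-1}]]$-lattices in $\widehat V=V\otimes\widehat K$, and we do not distinguish them.
We call $L$ a \emph{$d$-lattice} if $\theta L\subset z^dL$.
Its \emph{leading coefficient} is the endomorphism $z^{-d}\theta$ of $L/z^{-1}L$.

The local system of $V$ extends to $\CC^*$.
Hence $V$ extends uniquely to a meromorphic connection on $\PP^1$ whose only other singularity is a regular one at $0$ (see \cite{De}).
The extension is compatible with subconnections, quotients and tensor products.
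A lattice $\Lambda$ at $0$ is \emph{logarithmic} if $\theta\Lambda\subset\Lambda$.
Its \emph{exponents} are the eigenvalues of $\theta$ on $\Lambda/z\Lambda$.
The \emph{Deligne lattice} is the logarithmic lattice whose exponents have real parts in $[0,1)$.

A pair of lattices $(\Lambda,L)$ defines a vector bundle $E(\Lambda,L)$ on $\PP^1$.
Every subconnection of $V$ defines a subbundle.

\begin{lemma}\label{lem:trivial}
The connection $V$ has a standard form of degree at most $d$ if and only if $E(\Lambda,L)$ is trivial for some logarithmic lattice $\Lambda$ and some $d$-lattice $L$.
\end{lemma}
\begin{proof}
In a global frame of such a bundle, the matrix of $\theta$ is entire and has a pole of order at most $d$ at infinity.
Conversely, a standard form defines such a pair of lattices, by uniqueness of the extension.
\end{proof}

Let $\lambda_i$ be the exponents of $\Lambda$.
Choose a generator $e$ of $\det L$, write $\theta e=ae$, and let $\omega$ be the constant term of the Laurent series $a$.
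The residue theorem gives
\begin{equation}\label{eq:degree}
\deg E(\Lambda,L)=\omega-\sum\lambda_i.
\end{equation}

We use three classical facts from the formal theory (see \cite[Chapter~3]{PS} and \cite{Wa}).

\begin{enumerate}
\item[(F1)] The connection $\widehat V$ is a direct sum of \emph{blocks}.
A block has a basis $f_1,\dots,f_k$ over $\CC((z^{-1/e}))$ with
\[
\theta f_l=(\theta q+\nu)f_l+f_{l+1},\qquad f_{k+1}=0,
\]
where $\nu\in\CC$, and $q\in z^{1/e}\CC[z^{1/e}]$ has exactly $e$ conjugates over $\widehat K$.
\item[(F2)] An $r$-lattice exists if and only if every $q$ in (F1) has degree at most $r$ in $z$.
In that case, for every cyclic vector $v\in\widehat V$, the vectors $z^{-ri}\theta^iv$ with $0\le i<\dim V$ form a basis of an $r$-lattice $L_v$.
This is the Newton polygon criterion for the scalar operator annihilating $v$.
\item[(F3)] For an $r$-lattice $L$ with $r\ge1$, the generalized eigenspace decomposition of the leading coefficient lifts to a decomposition of $\widehat V$ into subconnections, compatible with $L$.
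\end{enumerate}

\section{Cyclic lattices}\label{sec:cyclic}

In this section, we choose a cyclic vector $v$ for which we can control the degrees of all subconnections.

Let $\cU$ be the ring of finite sums of formal expressions
\[
e^q\sum_\nu z^\nu p_\nu(\log z).
\]
Here $q$ is a polynomial without constant term in a fractional power of $z$, the $p_\nu$ are polynomials, and only finitely many $\nu$ occur in each right half-plane.
A \emph{solution} of $V$ is a $\widehat K$-linear map $\widehat V\to\cU$ commuting with $\theta$.
By (F1), the solutions form a $\CC$-vector space of dimension $\dim V$.

Given $q_1,\dots,q_m$, we write $s_{ij}$ for the degree of $q_i-q_j$ in $z$, with $s_{ij}=0$ if $q_i=q_j$.
The following computation underlies the Fuchs relation for irregular equations (compare \cite{BB}).
Dots stand for terms whose exponents have smaller real part.

\begin{lemma}\label{lem:wronskian}
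Let $y_i=e^{q_i}(z^{\nu_i}p_i(\log z)+\cdots)$ for $1\le i\le m$, with $p_i\ne0$.
Assume that, among the indices with a given pair $(q_i,\nu_i)$, the degrees of the $p_i$ are $0,1,2,\dots$, each occurring once.
Then
\[
\Wr(y_1,\dots,y_m)=\det(\theta^{j-1}y_i)=e^{\sum q_i}\Big(\gamma\, z^{\sum_i\nu_i+\sum_{i<j}s_{ij}}+\cdots\Big),\qquad\gamma\in\CC^*.
\]
\end{lemma}
\begin{proof}
We may assume that $p_1$ is constant, so that $y_1$ is invertible in $\cU$.
Put $\widetilde y_i=\theta(y_i/y_1)$ for $i\ge2$.
Then $\Wr(y_1,\dots,y_m)=y_1^m\Wr(\widetilde y_2,\dots,\widetilde y_m)$.
The element $\widetilde y_i$ has the same shape as $y_i$, with the pair $(q_i-q_1,\nu_i-\nu_1+s_{i1})$.
The degree of $p_i$ drops by one if $(q_i,\nu_i)=(q_1,\nu_1)$, and is unchanged otherwise.
We conclude by induction on $m$.
\end{proof}

\begin{proposition}\label{prop:cyclic}
Assume that $V$ has an $r$-lattice, where $r\ge1$, and let $\Lambda$ be the Deligne lattice.
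There is an $r$-lattice $L$ with non-derogatory leading coefficient which has the following property.
For every proper nonzero subconnection of $V$, the associated subbundle $E'$ of $E=E(\Lambda,L)$ satisfies
\[
\frac{\deg E'}{\rank E'}<1,\qquad\frac{\deg(E/E')}{\rank(E/E')}>-1.
\]
\end{proposition}
\begin{proof}
Decompose $\widehat V$ as in (F1), and let $v$ be the sum of the vectors $f_1$ of all the blocks.
The solutions of a block take on $f_1$ the values spanned by the monomials $e^{q'}z^\nu(\log z)^l$, where $q'$ is a conjugate of $q$ and $0\le l<k$.
Index these monomials, for all the blocks, by $i=1,\dots,n$, and let $(q_i,\nu_i)$ be the pair of the $i$-th one.
Put
\[
t_{ij}=r-s_{ij}\ge0,\qquad h_i=\frac12\sum_{j\ne i}t_{ij}.
\]
The number $h_i$ depends only on the conjugacy class of $q_i$.

Multiplying the basis of a block by a power of $z$ changes its $\nu$ by an arbitrary integer.
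For the blocks in each conjugacy class, we first arrange that the numbers $\re\nu$ are distinct, and that consecutive ones differ by at most $1$.
Let $\bar\nu_i$ be the mean of $\re\nu_j$ over all $j$ with $q_j=q_i$.
By a common shift of the blocks in each class, we also arrange that
\[
\epsilon_i=\bar\nu_i-h_i\in[0,1).
\]
The $n$ monomials are now distinct, so no nonzero solution vanishes on $v$.
Hence $v$ is cyclic.
Take $L=L_v$.
The class of $v$ is a cyclic vector for the leading coefficient, which is therefore non-derogatory.

Let $V''$ be a quotient of $V$ of dimension $m$, and let $E''$ be the associated quotient of $E$.
By (F2), the image of $L$ in $V''$ is the lattice attached to the image of $v$.
Its determinant is generated by
\begin{equation}\label{eq:generator}
z^{-r\binom m2}\,v\wedge\theta v\wedge\dots\wedge\theta^{m-1}v.
\end{equation}
The values on $v$ of the solutions of $V''$ form an $m$-dimensional subspace $Y$ of the span of the monomials.
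It is stable under $\partial/\partial(\log z)$ and under the projection to each exponential factor, because these operators are $\widehat K$-linear and commute with $\theta$.
For each exponential factor, order the monomials lexicographically by $(\re\nu,l)$, and choose a basis of $Y$ in echelon form.
Let $I\subset\{1,\dots,n\}$ be the set of its leading monomials.
This set is stable under lowering $l$, so Lemma~\ref{lem:wronskian} applies.
It shows that the number $\omega$ attached to \eqref{eq:generator} is
\[
\sum_{i\in I}\nu_i-\sum_{i<j\text{ in }I}t_{ij}
=\sum_{i\in I}(\nu_i-h_i)+\frac12\sum_{i\in I,\,j\notin I}t_{ij}.
\]
Let $\lambda''$ be the sum of the real parts of the exponents of $E''$ at $0$.
By \eqref{eq:degree},
\[
\deg E''=\sum_{i\in I}\epsilon_i-\lambda''+\Delta,\qquad
\Delta=\sum_{i\in I}(\re\nu_i-\bar\nu_i)+\frac12\sum_{i\in I,\,j\notin I}t_{ij}.
\]

We claim that $\Delta\ge0$.
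Suppose that an exponential factor occurs for $p$ indices, of which $a$ lie in $I$.
In increasing order, the corresponding $\re\nu_i$ have consecutive differences at most $1$.
So these indices contribute at least
\[
-\frac1p\sum_{1\le i\le a<j\le p}(j-i)=-\frac12a(p-a)
\]
to the first sum.
The pairs among them contribute $\frac12ra(p-a)$ to the second sum, and all other pairs contribute nonnegatively.
This proves the claim.

For $V''=V$ we have $\Delta=0$.
Let $E'$ be the kernel of $E\to E''$, and define $\lambda'$ in the same way as $\lambda''$.
For $0<m<n$ we obtain
\[
\deg E''\ge-\lambda''>-m,\qquad
\deg E'=\sum_{i\notin I}\epsilon_i-\lambda'-\Delta<n-m.\qedhere
\]
\end{proof}

\section{Moving the coordinate}\label{sec:moving}

We keep the bundle $E=E(\Lambda,L)$ of Proposition~\ref{prop:cyclic}, and deform it by changing the coordinate at infinity.

Let $B$ be a small polydisc around $0$ in the space of the parameters $c$ of \eqref{eq:coordinate}, and let $R$ be large.
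On $\CC\times B$, take the pullback of $E$ by $(w,c)\mapsto w$.
On $\{R<|w|\le\infty\}\times B$, take its pullback by $(w,c)\mapsto\varphi_c(w)$.
On the overlap, both bundles are flat, and they agree for $c=0$.
Gluing them by parallel transport gives a vector bundle $\cE$ on $\PP^1\times B$ with a flat meromorphic connection $\nabla$.

The fiber $E_c$ extends the connection $\varphi_c^*V$.
Its lattice at $0$ is logarithmic.
Its lattice at infinity is $\varphi_c^*L$, which is an $r$-lattice with the same leading coefficient as $L$.

We say that a bundle $\bigoplus\cO(d_i)$, with $d_1\le\dots\le d_n$, is \emph{gapless} if $d_{i+1}-d_i\le1$ for all $i$.

\begin{proposition}\label{prop:gapless}
The bundle $E_c$ is gapless for all $c$ outside a proper analytic subset of $B$.
If the monodromy of $V$ is non-derogatory, the same holds for the one-parameter family $\varphi_c(w)=w+c$.
\end{proposition}
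\begin{proof}
The splitting type of $E_c$ is constant on the complement $B^\circ$ of a proper analytic subset.
Suppose that it has $d_{i+1}-d_i\ge2$ for some $i$.
Over $B^\circ$, the summands of degree greater than $d_i$ form a subbundle $\cF\subset\cE$.
Let
\[
\sigma,\ \psi_j\colon\cF\longrightarrow\cE/\cF
\]
be the $\cO$-linear meromorphic maps induced by $\nabla_{w\partial_w}$ and $\nabla_{\partial/\partial c_j}$.
They are holomorphic on $\CC\times B^\circ$.

It suffices to prove that $\sigma=0$.
Indeed, in that case $\cF_c$ comes from a subconnection of $\varphi_c^*V$, hence from a subconnection $V'\subset V$.
Applying the construction of $\cE$ to $V'$ gives a subbundle of $\cE$ over all of $B$, with fibers $\cF_c$ at $c$ and $E'$ at $0$.
So $\deg\cF_c=\deg E'$.
The slopes of $\cF_c$ and $E_c/\cF_c$ differ by at least $2$, which contradicts Proposition~\ref{prop:cyclic}.

The vector field
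\[
\frac{\partial}{\partial c_j}-\xi_j\,w\frac{\partial}{\partial w},\qquad\xi_j=\frac{w^{-j-1}}{\varphi_c'(w)},
\]
is holomorphic near $w=\infty$ and annihilates $\varphi_c(w)$.
Its covariant derivative therefore kills a frame pulled back from $L$.
It follows that $\psi_j-\xi_j\sigma$ is holomorphic at $w=\infty$.

Fix $c\in B^\circ$.
The bundle $\mathcal Hom(\cF_c,E_c/\cF_c)$ is a sum of line bundles $\cO(-g)$ with $g\ge2$.
Identify one of them with $\cO(-g\cdot\infty)$, and keep the notation $\sigma,\psi_j$ for the components in it.
These components are polynomials in $w$, and
\begin{equation}\label{eq:compatibility}
\deg\sigma\le r-2,\qquad\psi_j-\xi_j\sigma=O(w^{-2}).
\end{equation}
If $\sigma\ne0$, take $j=\deg\sigma$.
Then $\xi_j\sigma=\gamma w^{-1}+O(w^{-2})$ with $\gamma\ne0$, which contradicts \eqref{eq:compatibility}.
This proves the first statement.

For the family of translations, we have only $j=0$, and $\xi_0=w^{-1}$.
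Each component of $\psi_0-\sigma/w$ has no terms of degree below $-1$, so it vanishes by \eqref{eq:compatibility}.
Thus $\cF$ is parallel along the lines $w+c=\text{const}$ in $\CC^*\times B^\circ$.
For $c\in B^\circ$ and small $w\ne0$, such a line contains the loop
\[
t\longmapsto(we^{it},\,c+w-we^{it}),\qquad0\le t\le2\pi,
\]
which generates $\pi_1(\CC^*\times B)$.
Hence the fiber of $\cF$ at $(w,c)$ is invariant under the monodromy.
A non-derogatory matrix has finitely many invariant subspaces.
By continuity, $\cF$ is constant in a flat frame on a nonempty open set.
So $\sigma$ vanishes there, and therefore everywhere.
\end{proof}

\section{Reduction to standard form}\label{sec:reduction}

We now modify a gapless bundle at infinity so as to make it trivial.

\begin{lemma}\label{lem:flag}
Let $N$ be a non-derogatory endomorphism of $\CC^n$, and let $F\subset\CC^n$ be a subspace of codimension $j$.
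For a general $u\in\CC^n$, the vectors $u,Nu,\dots,N^{j-1}u$ map to a basis of $\CC^n/F$.
\end{lemma}
\begin{proof}
The condition is Zariski open, so we need only one such $u$.
Let $u_0$ be a cyclic vector for $N$, and let $\ell_1,\dots,\ell_j$ be linear forms defining $F$.
The curve $u(t)=e^{tN}u_0$ spans $\CC^n$, so the functions $\ell_i(u(t))$ are linearly independent.
Their Wronskian $\det\big(\ell_i(N^{k-1}u(t))\big)$ is then nonzero for some $t$.
\end{proof}

\begin{proposition}\label{prop:shear}
Let $L$ be an $r$-lattice with non-derogatory leading coefficient, and assume that $E(\Lambda,L)$ is gapless.
Then $E(\Lambda,L')$ is trivial for some $(r+1)$-lattice $L'$.
\end{proposition}
\begin{proof}
Let $d_1\le\dots\le d_n$ be the splitting type.
Choose a frame $e_1,\dots,e_n$ over $\CC$ such that the $z^{d_i}e_i$ form a basis of $L$, and let $\bar e_i$ be their classes in $L/z^{-1}L$.
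For $u\in L$, put $u_i=(z^{-r}\theta)^{i-1}u$, with classes $\bar u_i$.
By Lemma~\ref{lem:flag}, we can choose $u$ such that
\begin{equation}\label{eq:opposite}
\bar u_1,\dots,\bar u_j,\bar e_{j+1},\dots,\bar e_n\quad\text{is a basis for every }0\le j\le n.
\end{equation}
In particular, $u_1,\dots,u_n$ is a basis of $L$.
Let $L'$ be the lattice with basis $z^{-d_i}u_i$.
We have
\[
z^{-r-1}\theta(z^{-d_i}u_i)=z^{-d_i-1}u_{i+1}-d_i\,z^{-r-1}\cdot z^{-d_i}u_i.
\]
For $i<n$, this lies in $L'$ because $d_{i+1}\le d_i+1$.
For $i=n$, it lies in $z^{-d_n}L\subset L'$.
So $L'$ is an $(r+1)$-lattice.

The bundle $E(\Lambda,L')$ has degree zero.
To see that it is trivial, it remains to exclude a nonzero section $s=\sum p_ie_i$, with polynomial coefficients, lying in $z^{-1}L'$.
Let $k$ be minimal with $s\in z^kL$, and let $\bar s\ne0$ be the class of $z^{-k}s$.
Since $\deg p_i\le k+d_i$, the vector $\bar s$ is a combination of the $\bar e_i$ with $d_i\ge-k$.
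Since $s\in z^{-1}L'$, it is a combination of the $\bar u_i$ with $d_i<-k$.
This contradicts \eqref{eq:opposite}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $V$ be a connection with an $r$-lattice, where $r\ge1$.
For all small $c$ outside a proper analytic subset, $\varphi_c^*V$ has a standard form of degree at most $r+1$.
If the monodromy of $V$ is non-derogatory, this holds for $\varphi_c(w)=w+c$ and every sufficiently small $c\ne0$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:cyclic} and~\ref{prop:gapless}, the bundle $E_c$ satisfies the hypotheses of Proposition~\ref{prop:shear} in the coordinate $w$.
Lemma~\ref{lem:trivial} then gives the standard form.
For the last statement, note that a proper analytic subset of a disc is discrete.
\end{proof}

\section{Examples and optimality}\label{sec:examples}

Fix $r\ge1$, and let $n=m^2$, where $m$ is a large odd integer.
In this section, we construct a connection of dimension $10n$ which needs degree $r+1$ in every coordinate.
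The constants implied by $O(\cdot)$ depend only on $r$.

\subsection{Chains and levels}

A \emph{type} is a rank one formal connection with a generator $e$, satisfying $\theta e=ae$, of one of two kinds.
At $0$, we take $a$ to be a real constant in $(-\frac12,\frac12)$.
At infinity, we take $a\in z\CC[z]$ of degree at most $r$.
Extensions between different types at the same point split.

A \emph{chain} of type $a$ is a formal connection with a basis $e_1,\dots,e_k$ such that $(\theta-a)e_l=e_{l-1}$, where $e_0=0$.
A lattice in a chain induces a lattice in each graded piece $\langle e_1,\dots,e_l\rangle/\langle e_1,\dots,e_{l-1}\rangle$.
It is generated by $z^{-b_l}e_l$ at $0$, or by $z^{b_l}e_l$ at infinity.
We call the integers $b_l$ the \emph{levels} of the lattice.

\begin{lemma}\label{lem:levels}
\begin{enumerate}
\item A logarithmic lattice in a sum of chains of distinct types at $0$ is the sum of its intersections with the chains.
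In each chain it has the basis $z^{-b_l}e_l$, and $b_l\ge b_{l+1}$.
\item Consider a sum of chains at infinity whose types have distinct coefficients of $z^r$.
An $r$-lattice in it is the sum of its intersections with the chains.
In each chain we have $b_l\ge b_{l+1}-r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A formal logarithmic lattice is the product of its intersections with the generalized eigenspaces of $\theta$.
These eigenspaces are the $\CC$-spans of $z^je_1,\dots,z^je_k$, one for each chain and each $j\in\ZZ$.
Their $\theta$-stable subspaces are spanned by initial segments.
This proves (1).

The decomposition in (2) is (F3).
For the inequality, pass to the subquotient with basis $e_l,e_{l+1}$.
The induced lattice contains a vector $x=z^{b_{l+1}}(e_{l+1}+ge_l)$ with $g\in\widehat K$.
It then contains
\[
z^{-r}(\theta-a-b_{l+1})x=z^{b_{l+1}-r}(1+\theta g)e_l.
\]
Since $1+\theta g$ has constant term $1$, we get $b_l\ge b_{l+1}-r$.
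\end{proof}

\subsection{The construction}

For $u\ne u'$, let $M(u,u',\mu,\kappa)$ be the rank two connection on which $\theta$ has the matrix
\[
\begin{pmatrix}uz^r+\mu&1\\ \kappa&u'z^r-\mu\end{pmatrix}.
\]
Its exponents at $0$ are $\pm\sqrt{\mu^2+\kappa}$.
At infinity, it is formally isomorphic to its diagonal part.

Put
\[
S_1=M(\tfrac12,-\tfrac12,\tfrac12,-\tfrac14),\qquad S=\Sym^{n-1}S_1.
\]
At $0$, the connection $S$ is a chain of type $0$ and length $n$.
At infinity, it is the sum of the types $jz^r$, where $j$ runs over the integers with $|j|\le(n-1)/2$.
We identify this set of integers with $\ZZ/n$, and add indices in this group.

Let $t_1=1$ and $t_2=m$.
For $s\in\{1,2\}$ and $j\in\ZZ/n$, choose distinct numbers $u_{s,j}\in\CC\setminus\ZZ$ and distinct numbers $\lambda_{s,j}\in(0,\frac12)$.
Set
\[
A_{s,j}=M(j,u_{s,j},0,\lambda_{s,j}^2),\qquad
B_{s,j}=M(j+t_s,u_{s,j},0,\lambda_{s,j}^2).
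\]
The types $u_{s,j}z^r$ and $\pm\lambda_{s,j}$ occur only in $A_{s,j}$ and $B_{s,j}$.
We call them the \emph{private types} of this pair.
Define six layers
\[
(M_1,\dots,M_6)=\Big(\bigoplus_jA_{1,j},\ \bigoplus_jA_{2,j},\ S,\ S,\ \bigoplus_jB_{2,j},\ \bigoplus_jB_{1,j}\Big).
\]

\begin{lemma}\label{lem:extension}
There is a connection $V$ with a filtration $0=V_0\subset\dots\subset V_6=V$ such that $V_k/V_{k-1}=M_k$, and such that, both at $0$ and at infinity, the formal part of $V$ of each type is a single chain.
\end{lemma}
\begin{proof}
Suppose that $V_{k-1}$ has been constructed.
Define $V_k$ by a block triangular matrix whose off-diagonal block $C\colon M_k\to V_{k-1}$ has Laurent polynomial entries.
It is regular at $0$, being an extension of regular connections.

Consider a type which occurs in both $V_{k-1}$ and $M_k$.
The corresponding part of $V_k$ is the tensor product of that type with a unipotent connection.
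It is thus described by a nilpotent matrix, which is an extension of two Jordan blocks.
This matrix is a single block exactly when the induced extension of the first graded piece of the chain in $M_k$ by the last graded piece of the chain in $V_{k-1}$ does not split.

The class of that extension is the constant term of $\ell(Ce_1)$, where $e_1$ is the first vector of the chain in $M_k$, and $\ell$ is the last coordinate on the chain in $V_{k-1}$.
This is a nonzero linear function of $C$.
There are finitely many types, so some $C$ works for all of them.
\end{proof}

The connection $V$ has an $r$-lattice but no $(r-1)$-lattice, by (F2).
Its monodromy is non-derogatory.

\subsection{The obstruction}

\begin{theorem}\label{thm:sharp}
If $m$ is sufficiently large, then $V$ has no standard form of degree at most $r$ in any local coordinate at infinity.
\end{theorem}
\begin{proof}
A change of coordinate preserves the filtration, the decompositions of the layers, the identity $S=\Sym^{n-1}S_1$, and the monodromy.
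At infinity, it takes chains to chains, and multiplies the coefficients of $z^r$ in all types by one nonzero constant.
It also preserves the formal exponents $\frac12\bmod\ZZ$ of $S_1$.
We use only these properties, so we may call the new coordinate $z$, and keep the labels of the types.

By Lemma~\ref{lem:trivial}, we must show that $E=E(\Lambda,L)$ is not trivial when $\Lambda$ is logarithmic and $L$ is an $r$-lattice.
Suppose that it is.
Then its subbundles have degree at most $0$, and its quotient bundles have degree at least $0$.
Let $E_k$ be the subbundle defined by $V_k$, and put $G_k=E_k/E_{k-1}$.
By Lemma~\ref{lem:levels}, the lattices split according to types.
Hence $G_s$ and $G_{7-s}$ split according to the summands $A_{s,j}$ and $B_{s,j}$.
Let $\alpha_{s,j}$ and $\beta_{s,j}$ be the degrees of these pieces.

\smallskip
\emph{Step 1: the levels at infinity are nearly constant.}
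Let $b_{k,j}$ be the level of the type $jz^r$ in the layer $M_k$.
Let $x_{s,j}$ and $y_{s,j}$ be the sums of the levels of the three private types in $A_{s,j}$ and in $B_{s,j}$.
By \eqref{eq:degree} and Lemma~\ref{lem:levels},
\begin{gather}
\alpha_{s,j}=b_{s,j}+x_{s,j},\qquad\beta_{s,j}=b_{7-s,j+t_s}+y_{s,j},\label{eq:pieces}\\
b_{k,j}-b_{k+1,j}\ge-r,\qquad x_{s,j}-y_{s,j}\ge-r.\label{eq:links}
\end{gather}
Summing \eqref{eq:pieces} over $j$ gives
\begin{equation}\label{eq:telescope}
\deg G_s-\deg G_{7-s}=\sum_j\Big(x_{s,j}-y_{s,j}+\sum_{k=s}^{6-s}(b_{k,j}-b_{k+1,j})\Big)\ge-6rn.
\end{equation}
We regard $b_k,x_s,y_s,\alpha_s,\beta_s$ as functions on $\ZZ/n$, and write $\|\cdot\|$ for the $\ell^1$-norm.

Since $\alpha_{1,j}\le0\le\beta_{1,j}$, inequality \eqref{eq:telescope} gives $\|\alpha_1\|+\|\beta_1\|\le6rn$.
Next, for any $J\subset\ZZ/n$, the number $\deg G_1+\sum_J\alpha_{2,j}$ is the degree of a subbundle of $E$, and $\deg G_6+\sum_J\beta_{2,j}$ is the degree of a quotient.
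So the positive part of $\alpha_2$ and the negative part of $\beta_2$ have norm $O(n)$.
With \eqref{eq:telescope} for $s=2$, this gives $\|\alpha_2\|+\|\beta_2\|=O(n)$.

The left-hand side of \eqref{eq:telescope} is therefore $O(n)$ for both values of $s$.
By \eqref{eq:links}, we deduce
\[
\|b_k-b_{k+1}\|=O(n),\qquad\|x_s-y_s\|=O(n).
\]
Now \eqref{eq:pieces} shows that $\|b_3-b_3(\cdot+t_s)\|=O(n)$.
Every $t\in\ZZ/n$ is a sum of at most $2m$ terms equal to $1$ or $m$.
Hence $\|b_3-b_3(\cdot+t)\|=O(n^{3/2})$ for all $t$.
Averaging over $t$, we find $j_0$ with $\sum_j|b_{3,j}-b_{3,j_0}|=O(n^{3/2})$.
Multiplying $\Lambda$ and $L$ by the same power of $z$ does not change the bundles up to isomorphism.
So we may assume that $b_{3,j_0}=0$, and then
\begin{equation}\label{eq:small}
\|b_3\|+\|b_4\|=O(n^{3/2}).
\end{equation}

\smallskip
\emph{Step 2: a reference bundle.}
Extend $S_1$ to a bundle $D_1$ as follows.
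At $0$, take the Deligne lattice, whose exponents are zero.
At infinity, take the sum of the two rank one lattices with $\omega=\frac12$.
By \eqref{eq:degree}, $\deg D_1=1$.
So $D_1=\cO(p)\oplus\cO(1-p)$ for some $p\ge1$.
The bundle
\[
D=\big(\Sym^{n-1}D_1\big)\big(-\tfrac{n-1}2\cdot\infty\big)\simeq\bigoplus_{|i|\le(n-1)/2}\cO\big((2p-1)i\big)
\]
is the extension of $S$ with all levels equal to zero.
It satisfies
\begin{equation}\label{eq:large}
h^0(D(-1))=h^1(D(-1))\ge\frac{n^2-1}8.
\end{equation}

\smallskip
\emph{Step 3: the contradiction.}
At $0$, the two copies of $S$ form one chain of length $2n$.
Let $a_1\ge\dots\ge a_{2n}$ be its levels.

Suppose that $a_n\ge0$.
By Lemma~\ref{lem:levels}, $G_3$ contains $D$ at $0$.
Thus $G_3\cap D$ has colength at most $\|b_3\|$ in $D$.
Since $E_2(-1)$ and $E_3(-1)$ have no sections, we obtain
\[
h^0(D(-1))-\|b_3\|\le h^0(G_3(-1))\le h^1(E_2(-1))=-\deg E_2=O(n).
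\]

Suppose that $a_n<0$.
Then $G_4$ is contained in $D$ at $0$.
Thus $D$ has colength at most $\|b_4\|$ in $G_4+D$.
Since $H^1$ vanishes for every quotient of $E(-1)$, we obtain
\[
h^1(D(-1))-\|b_4\|\le h^1(G_4(-1))\le h^0\big((E/E_4)(-1)\big)=\deg(E/E_4)=O(n).
\]

In both cases, \eqref{eq:small} and \eqref{eq:large} give $n^2=O(n^{3/2})$.
The implied constant depends only on $r$, and not on the coordinate.
This is impossible for large $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} D.~V.~Anosov and A.~A.~Bolibruch, \emph{The Riemann--Hilbert problem}, Aspects of Mathematics E22, Vieweg, 1994.

\bibitem{Ba89} W.~Balser, \emph{Meromorphic transformation to Birkhoff standard form in dimension three}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989).

\bibitem{Ba04} W.~Balser, \emph{Birkhoff's reduction problem}, Russian Math. Surveys 59 (2004), 1047--1059.

\bibitem{BB} D.~Bertrand and F.~Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

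\bibitem{Bi} G.~D.~Birkhoff, \emph{Equivalent singular points of ordinary linear differential equations}, Math. Ann. 74 (1913).

\bibitem{BHH} I.~Biswas, V.~Heu and J.~Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, Math. Ann. 366 (2016).

\bibitem{Bo} A.~A.~Bolibrukh, \emph{On analytic transformation to Birkhoff standard form}, Proc. Steklov Inst. Math. 203 (1995), 29--35.

\bibitem{BMM} A.~A.~Bolibruch, S.~Malek and C.~Mitschi, \emph{On the generalized Riemann--Hilbert problem with irregular singularities}, arXiv:math/0410483.

\bibitem{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Mathematics 163, Springer, 1970.

\bibitem{GV} R.~R.~Gontsov and I.~V.~Vyugin, \emph{Some addition to the generalized Riemann--Hilbert problem}, arXiv:0804.0609.

\bibitem{He} V.~Heu, \emph{Stability of rank 2 vector bundles along isomonodromic deformations}, Math. Ann. 344 (2009).

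\bibitem{JLP} W.~Jurkat, D.~Lutz and A.~Peyerimhoff, \emph{Birkhoff invariants and effective calculations for meromorphic linear differential equations, I}, J. Math. Anal. Appl. 53 (1976).

\bibitem{LL} A.~Landesman and D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).

\bibitem{Ma} P.~Masani, \emph{On a result of G.~D.~Birkhoff on linear differential systems}, Proc. Amer. Math. Soc. 10 (1959).

\bibitem{PS} M.~van der Put and M.~F.~Singer, \emph{Galois theory of linear differential equations}, Grundlehren der mathematischen Wissenschaften 328, Springer, 2003.

\bibitem{Tu} H.~L.~Turrittin, \emph{Reduction of ordinary differential equations to the Birkhoff canonical form}, Trans. Amer. Math. Soc. 107 (1963).

\bibitem{Wa} W.~Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.

\end{thebibliography}

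\end{document}
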